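\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{lem}{Lemma}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ssum}[1]{\sum_{\substack{#1}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Integers divisible by a large shifted prime]{An asymptotic formula for the number of integers divisible by a large shifted prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(x,y)$ count the integers $n\le x$ which are divisible by $p-1$ for some prime $p>y$. We find the asymptotic behavior of $N(x,y)$ in the whole range $y\to\infty$, $x/y\to\infty$. Unless $y$ is close to $x$, the main term contains a periodic function of $\log\log y$.
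\end{abstract}

\maketitle

\section{Introduction}

For $x\ge y\ge 3$, denote by $N(x,y)$ the number of $n\le x$ such that $p-1\mid n$ for at least one prime $p>y$. By the von Staudt--Clausen theorem, these are the $n$ for which the denominator of the $n$th Bernoulli number has a prime factor exceeding $y$. It was in this connection that Erd\H os and Wagstaff \cite{EW} proved $N(x,y)\ll x(\log y)^{-c}$ for some $c>0$. McNew, Pollack and Pomerance \cite{MPP} found the best exponent, and Ford \cite{F} found the order of magnitude. To state their results, write $\log_2=\log\log$ and define $\alpha,\theta,\delta,\delta_\alpha$ by
\[
\frac xy=e^{(\log x)^\alpha},\quad \alpha=\frac1{\log4}+\frac{\theta}{\sqrt{\log_2x}},\quad
\delta=1-\frac{1+\log\log2}{\log2},\quad \delta_\alpha=\delta+\alpha-1-\frac{\log\alpha}{\log2}.
\]

\begin{thmA}[\cite{MPP,F}]
(i) For $3\le y\le x$ we have $N(x,y)\ll x(\log y)^{-\delta}(\log_2y)^{-1/2}$. This is the true order when $y\le x^{1-c}$ with $c>0$ fixed.

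(ii) If $y\ge x^{1/2}$ and $\theta\ge0$, then $N(x,y)\asymp x(\log x)^{-\delta_\alpha}/\max(1,\theta)$.

(iii) If $y\le x/2$ and $\theta\le0$, then $N(x,y)\asymp x\log(x/y)/\log x$. The two sides are asymptotically equal if $x/y\to\infty$ and $\theta\to-\infty$.
\end{thmA}

The asymptotic formula in Theorem A thus needs $y>x\exp\{-(\log x)^{1/\log 4}\}$. Here we obtain one in every range. The main term has an arithmetic factor, coming from the small prime factors of $n$, and a probabilistic factor, coming from the large ones. The first is
\[
A(s)=\prod_p\Big(1-\frac1p\Big)^{2^s}\sum_{a\ge0}\frac{\sigma_p(a)^s}{p^a},\qquad
\sigma_p(a)=\frac p{p-1}\Big(a+\frac{p-2}{p-1}\Big),
\]
where $0^s=0$. The product converges absolutely and is analytic for $\Re s>0$, and $A(1)=1$.

For the second, let $1/\log2\le\rho\le2$ and $1\le u\le\infty$. Given a random sequence $(t_i)$ of positive numbers, put $\Sigma=\sum_i\eps_it_i$, where the $\eps_i\in\{0,1\}$ are independent fair coins. The symbols $\E_\eps$ and $\PP_\eps$ refer to the coins alone. Let $G(t)=1/t$ for $t>1$ and $G(t)=0$ otherwise. If $1<u<\infty$, let $(t_i)$ have the Poisson--Dirichlet law with parameter $\rho$, and put
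\[
c_u=\frac{u^{\rho-1}}{\Gamma(\rho)},\qquad D_u=\E_\eps G(u\Sigma).
\]
If $u=1$ or $u=\infty$, let $(t_i)$ be a Poisson process on $(0,1]$ of intensity $\rho\,dt/t$, and put
\[
c_1=c_\infty=e^{\gamma(\rho-1)},\qquad D_1=\PP_\eps(\Sigma<1),\qquad
D_\infty=\sum_{\mathcal I}\E_\eps G\Big(\Sigma+\sum_{t\in\mathcal I}t\Big).
\]
Here $\gamma$ is Euler's constant, and $\mathcal I$ runs over all finite subsets of an independent Poisson process on $(1,\infty)$ of intensity $dt/t$. Finally, for $\rho<2$ define a function of $\xi$ with period $1$ by
\begin{equation}\label{F}
F(\rho,u;\xi)=\frac{c_u}{\sqrt{2\pi\log2}}\sum_{m\in\mathbb Z}\frac{\Gamma(1-s_m)}{s_m}A(s_m)\,\E\big[D_u^{s_m}\big]e^{-2\pi im\xi},
\qquad s_m=\frac{\log\rho+2\pi im}{\log2}.
\end{equation}
When $u=\infty$ we use only $\rho=1/\log2$, and we shall see that the expectations are then finite.

\begin{thm}\label{main}
Suppose that $y\to\infty$ and $x/y\to\infty$. Put $u=\frac{\log x}{\log y}$ and $\xi=\frac{\log_2y}{\log2}$.

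(i) For fixed $c>0$, uniformly for $y\le x^{1-c}$,
\[
N(x,y)\sim F\Big(\frac1{\log2},u;\xi\Big)\frac{x}{(\log y)^\delta(\log_2y)^{1/2}}.
\]
The first factor is a positive continuous function of $(u,\xi)\in(1,\infty]\times\mathbb R$.

(ii) If $y=x^{1-o(1)}$ and $\theta\to+\infty$, then
\[
N(x,y)\sim F\Big(\frac1{\alpha\log2},1;\xi\Big)\frac{x}{(\log x)^{\delta_\alpha}(\log_2x)^{1/2}}.
\]

(iii) If $\theta$ is bounded above, then, with $\Phi$ the standard normal distribution function,
\[
N(x,y)\sim\Phi\big(-2\theta\sqrt{\log2}\,\big)\frac{x\log(x/y)}{\log x}.
\]
\end{thm}

The proof also gives the distribution of the number of large shifted prime divisors. Let $N_r(x,y)$ count the $n\le x$ such that $p-1\mid n$ for exactly $r$ primes $p>y$.

\begin{thm}\label{exact}
Fix $r\ge1$. Parts (i) and (ii) of Theorem \ref{main} hold for $N_r(x,y)$ if $\Gamma(1-s_m)/s_m$ is replaced by $\Gamma(r-s_m)/r!$ in \eqref{F}. In the range of part (iii), $N_1(x,y)\sim N(x,y)$.
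\end{thm}

The periodic factor cannot in general be replaced by a constant, although it varies very little.

\begin{thm}\label{osc}
The function $F(\rho,1;\cdot)$ is nonconstant for every $\rho\in[1/\log2,2)$. So is $F(1/\log2,u;\cdot)$ for all $u>1$ sufficiently close to $1$. Each periodic function in Theorem \ref{main} differs from its mean value by less than $3\cdot10^{-7}$ times that value.
\end{thm}

\textbf{Remarks.} There is no gap between the parts of Theorem \ref{main}: any sequence with $y\to\infty$ and $x/y\to\infty$ has a subsequence to which one of them applies. Letting $x\to\infty$ first, we find that the set studied by Erd\H os and Wagstaff has density
\[
\lim_{x\to\infty}\frac{N(x,y)}x\sim\frac{F(1/\log2,\infty;\xi)}{(\log y)^\delta(\log_2y)^{1/2}}\qquad(y\to\infty).
\]
In the range of part (i), $N_1(x,y)/N(x,y)$ is eventually within $2\cdot10^{-6}$ of $-\log\log2/\log2=0.528766\ldots$; see Section 7. We obtain no rate of convergence, and we have not decided whether $F(1/\log2,u;\cdot)$ is nonconstant for every $u$. A periodic factor of a similar kind occurs in the work of Green and Sawhney \cite{GS} on permutations fixing a set of given size.

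The main step is a Poisson law for the number of shifted prime divisors of $n$. As in Gallagher's work on primes in short intervals \cite{Gal}, it is deduced from moments. For the unrestricted moments of $\#\{p:p-1\mid n\}$, Gabdullin \cite{Gab} found the order of magnitude, and Ding and Fan \cite{DF} proved asymptotic formulas under the Elliott--Halberstam conjecture. Those moments are governed by integers with far more divisors than the ones which matter here.

We assume no conjecture, but we rely on one deep recent result, a theorem of Hughes \cite{Hu}, quoted as Lemma \ref{Hughes}. It develops a method which originates in OpenAI's proof of the Poisson--Dirichlet law for shifted primes \cite{OAI} and in subsequent work of L\"u, Wang and Wu. The paper \cite{Hu} is a preprint; its author reports a formal verification of this theorem in Lean from published results. Apart from it and Theorem A, our tools are classical.

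\medskip
\textbf{Notation.} The letters $p,q$ denote primes. We write $\tau(n)$ for the number of divisors of $n$, $\omega(n)$ for the number of its distinct prime factors, and $n_v$ for its largest divisor having no prime factor above $v$. Also $(m)_j=m(m-1)\cdots(m-j+1)$. Throughout, $L=\log y=2^\xi$.

\section{Heuristic discussion}

Let $f(d)=1$ if $d+1$ is prime and $f(d)=0$ otherwise. If we know which primes divide $d$, and nothing else about its residues, the natural guess for $f(d)$ is
\begin{equation}\label{g}
g(d)=\frac{\fs(d)}{\log(d+1)},\qquad \fs(d)=\prod_p\fs_p(d),\qquad
\fs_p(d)=\begin{cases}p/(p-1),&p\mid d,\\ 1-(p-1)^{-2},&p\nmid d.\end{cases}
\end{equation}
Note that $\sum_{i=0}^a\fs_p(p^i)=\sigma_p(a)$. These definitions are all that the proofs take from this section.

One expects the number of $d\mid n$ with $d>y$ and $f(d)=1$ to be a Poisson variable with mean $\lambda(n)=\sum_{d\mid n,\,d>y}g(d)$, so that $N(x,y)\approx\sum_{n\le x}(1-e^{-\lambda(n)})$. If $n$ has $k$ prime factors of the relevant size, then $\lambda(n)\approx2^{k-\xi}SD$, where $S$ depends on the smallest prime factors and $D$ on the largest. In ranges (i) and (ii), the number of such $n$ falls by a factor $\rho\in(1,2)$ when $k$ increases by $1$, while $\lambda(n)$ doubles. For fixed $\rho$ the sum is therefore dominated by $k=\xi+O(1)$. Since $k$ is an integer, the answer depends on $\xi$ modulo $1$.

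The $j$th moment counts $n$ together with divisors $d_1,\dots,d_j$ such that every $d_i+1$ is prime. This looks like a problem about prime $j$-tuples. Typically, however, each $d_i$ has many fairly small prime factors which divide none of the others. Varying them changes $d_i$ and $n$, but preserves $\tau(n)$ and the other divisors. Hughes' theorem shows that this short average is enough to replace $f(d_i)$ by $g(d_i)$. The $j$ primality conditions can then be removed one at a time.

\section{Tools from the anatomy of integers}

In this section $Z$ is large, and
\[
P_k=\frac{(\log_2Z)^k}{k!\log Z},\qquad b(n)=\prod_{p^a\|n_Z}\frac{(a+1)p}{2(p-1)}\ge1.
\]

\begin{lem}\label{HR}
Let $0\le k\le10\log_2Z$.

(i) For $t\ge Z$, the sum of $b(n)^2$ over $n\le t$ with $\omega(n_Z)=k$ is $O(tP_k)$.

(ii) If $k\ge1.1\log_2Z$ and $t>0$, there are $O(tP_k)$ integers $n\le t$ with $\omega(n_Z)=k$.

(iii) If $k\ge1.2\log_2Z$ and $2\le v\le Z$, the sum of $\log n_v$ over these integers is $O(tP_k\log v)$.
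\end{lem}

\begin{proof}
We have $\log t\le t/n+\sum_{p^a\|n}\log p^a$ and $\sum_{p^a\le w}b(p^a)^2\log p^a\ll w$. Hence the sum in (i) is
\[
\ll\frac t{\log t}\ssum{m\le t\\ \omega(m_Z)\in\{k-1,k\}}\frac{b(m)^2}m
\ll\frac t{\log Z}\ssum{l\in\{k-1,k\}\\ l\ge0}\frac{(\log_2Z+O(1))^l}{l!}\ll tP_k.
\]
This also gives (ii) for $t\ge Z$. For $3\le t<Z$, the Hardy--Ramanujan inequality bounds the count by $O(te^{-w}(w+C)^{k-1}/(k-1)!)$, where $w=\log_2t$ and $C$ is a constant. Since $e^{-w}(w+C)^{k-1}$ increases for $0\le w\le\log_2Z$, this is $O(tP_k)$. For $t<3$ the count is zero. For (iii), write $\log n_v=\sum_{p\le v}\sum_{p^a\mid n}\log p$ and apply (ii) to $n/p^a$.
\end{proof}

For a positive integer $W$, put
\[
H_W(\zeta)=\prod_p\Big(1-\frac1p\Big)^\zeta\Big(1+\frac{\zeta\,1_{p\nmid W}}{p-1}\Big).
\]

\begin{lem}\label{SS}
Fix $W$. Suppose that $Z\to\infty$, that $k/\log_2Z\to\rho\in[1/\log2,2]$, and that either $x=Z$ or $\log x/\log Z\to\infty$. Put $\kappa=1/\Gamma(\rho)$ in the first case and $\kappa=e^{\gamma(\rho-1)}$ in the second. Then
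\[
\#\{n\le x:(n,W)=1,\ \omega(n_Z)=k\}\sim\kappa H_W(\rho)\,xP_k.
\]
\end{lem}

\begin{proof}
The first case is the Sathe--Selberg theorem for integers coprime to $W$; see \cite[Ch.~II.6]{Ten}. In the second, Lemma \ref{HR} (iii) lets us discard the $n$ with $n_Z>\sqrt x$. By the fundamental lemma of the sieve, each admissible value $m\le\sqrt x$ of $n_Z$ occurs $(1+o(1))e^{-\gamma}x/(m\log Z)$ times. The sum of $1/m$ may be extended to all admissible $m$, since
\[
\ssum{m=m_Z>\sqrt x\\ \omega(m)=k}\frac1m\le\frac2{\log x}\ssum{p\le Z\\ a\ge1}\frac{\log p^a}{p^a}\ssum{m=m_Z\\ \omega(m)=k-1}\frac1m\ll\frac{\log Z}{\log x}\,\frac{(\log_2Z)^k}{k!}.
\]
The completed sum is the coefficient of $\zeta^k$ in
\[
\prod_{p\le Z,\ p\nmid W}\Big(1+\frac\zeta{p-1}\Big)=(\log Z)^\zeta\big(e^{\gamma\zeta}H_W(\zeta)+o(1)\big)\qquad(|\zeta|\le3).
\]
Cauchy's formula on $|\zeta|=k/\log_2Z$ shows that it is asymptotic to $e^{\gamma\rho}H_W(\rho)(\log_2Z)^k/k!$.
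\end{proof}

Let the $a_p$ be independent random variables, also independent of $(t_i)$, with
\[
\PP(a_p=0)=\Big(1+\frac\rho{p-1}\Big)^{-1},\qquad \PP(a_p=a)=\frac\rho{p^a}\Big(1+\frac\rho{p-1}\Big)^{-1}\quad(a\ge1).
\]
The Poisson--Dirichlet limit for integers with a prescribed number of prime factors is known; see Arratia, Kochman and Miller \cite{AKM}. We follow their use of correlation functions to get the joint law that we need.

\begin{lem}\label{joint}
Under the hypotheses of Lemma \ref{SS}, choose $n$ uniformly among the integers $n\le x$ with $\omega(n_Z)=k$. Fix $0<\eta<1$. The exponents in $n$ of the primes $p\mid W$, and the set
\[
\{\log p/\log Z:\ p\mid n,\ Z^\eta<p\le Z\},
\]
converge jointly in law to $(a_p)_{p\mid W}$ and $\{t_i:t_i>\eta\}$. Here $(t_i)$ is Poisson--Dirichlet with parameter $\rho$ if $x=Z$, and is a Poisson process on $(0,1]$ of intensity $\rho\,dt/t$ in the other case.
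\end{lem}

\begin{proof}
Fix $h$ composed of primes dividing $W$, and let $\mathcal E$ be the event that $h\mid n$ and $(n/h,W)=1$. Fix $j\ge0$, take distinct primes $p_i=Z^{w_i}$ with $\eta<w_i\le1$ for $1\le i\le j$, and write $n=hp_1\cdots p_jm$. There are $O(xZ^{-\eta}/(p_1\cdots p_j))$ values of $m$ divisible by some $p_i$, which is negligible. For the rest, the conditions on $m$ are $(m,W)=1$ and $\omega(m_Z)=k-j-\omega(h)$. Apply Lemma \ref{SS}, replacing $Z$ by $x/(hp_1\cdots p_j)$ in the first case. We get
\[
\PP(\mathcal E,\ p_1\cdots p_j\mid n)\sim\frac{\rho^{\omega(h)}}h\prod_{p\mid W}\Big(1+\frac\rho{p-1}\Big)^{-1}\frac{\rho^j\,R}{p_1\cdots p_j},
\]
where $R=(1-\sum w_i)^{\rho-1}$ in the first case and $R=1$ in the second. This is uniform, provided in the first case that $\sum w_i$ is at most a constant less than $1$. The probability is always $O(1/(p_1\cdots p_j))$ by Lemma \ref{HR} (ii), and in the first case it vanishes when $\sum w_i>1$; there we put $R=0$.

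The case $j=0$ gives the limit of $\PP(\mathcal E)$. By Mertens' theorem, the $j$th factorial moment measure of our set, conditional on $\mathcal E$, tends to the measure with density $\rho^jR/(w_1\cdots w_j)$. These are the correlation functions of the stated processes (see \cite{AKM} for the first). In each process the number of points above $\eta$ is bounded or Poisson, so the method of moments applies.
\end{proof}

We also recall that $\Sigma$ has no atoms when both $(t_i)$ and the coins are random. In the Poisson--Dirichlet case it has the beta law with parameters $\rho/2,\rho/2$. In the Poisson case it is the sum of a Poisson process of intensity $(\rho/2)\,dt/t$, and has a generalized Dickman law; for $\rho=2$ its density on $[0,1]$ is $e^{-\gamma}$. See \cite{ABT}.

\section{Tools from sieve methods and the distribution of primes}

\begin{lem}\label{box}
Fix $j,l\ge1$. Let $E\ge16$, and let $(e_i,J_i)$, $1\le i\le j$, be distinct pairs, where $e_i\le E$ is a positive integer and $\emptyset\ne J_i\subseteq\{1,\dots,l\}$. Let $Q_1,\dots,Q_l\ge V\ge2$. The number of choices of primes $q_t\in(Q_t,2Q_t]$, $1\le t\le l$, for which every $e_i\prod_{t\in J_i}q_t+1$ is prime is
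\[
\ll Q_1\cdots Q_l\Big(\frac{\log_2E}{\log V}\Big)^{j+l}.
\]
\end{lem}

\begin{proof}
Let $\Delta$ be the product of the $e_i$ and of the nonzero numbers $|e_i-e_{i'}|$. Let $p\nmid\Delta$. For a random point of $(\mathbb F_p^\times)^l$, each equation $e_i\prod_{t\in J_i}X_t=-1$ holds with probability $1/(p-1)$. Two of the equations are incompatible if $J_i=J_{i'}$. Otherwise they are independent, as some variable occurs in only one of them. So the polynomial
\[
X_1\cdots X_l\prod_{i\le j}\Big(e_i\prod_{t\in J_i}X_t+1\Big)
\]
vanishes on a proportion $(j+l)/p+O(p^{-2})$ of $\mathbb F_p^l$. For $d\le V^{1/4}$, each residue class modulo $d$ contains $Q_1\cdots Q_l\,d^{-l}(1+O(d/V))$ integer points of the box. Apply an upper bound sieve of level $V^{1/4}$, using the primes $p\nmid\Delta$ between a large constant and $V^{1/8}$. The count is $\ll Q_1\cdots Q_l(\Delta/\phi(\Delta))^{j+l}(\log V)^{-j-l}$, and $\Delta/\phi(\Delta)\ll\log_2E$.
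\end{proof}

Let $\Lambda_w(n)=\prod_{p\le w}\frac p{p-1}$ if $n$ has no prime factor $p\le w$, and $\Lambda_w(n)=0$ otherwise. Given disjoint sets of primes $\cQ_i$ and a set $T$ of indices, let $\cA_T$ be the set of products $\prod_{i\in T}q_i$ with $q_i\in\cQ_i$.

\begin{lem}[Hughes \cite{Hu}, Theorem 12]\label{Hughes}
Fix $c\ge2$ and $A>0$. There are constants $K$ and $B_0$ with the following property. For large $X$, put $w_i=(8c)^{i-1}(\log X)^{1/10}$. Let $T$ be a set of $K$ indices $i\ge1$ with $cw_i\le(\log X)^{1/4}$, and for $i\in T$ let $\cQ_i$ be any set of primes with $w_i<\log p\le cw_i$. If $(\log X)^{B_0}\le w\le\exp\{(\log X)^{9/10}\}$, then
\[
\sum_{h\ge1}\bigg|\ssum{a\in\cA_T\\ X<ah+1\le2X}\big(\Lambda(ah+1)-\Lambda_w(ah+1)\big)\bigg|\ll_{c,A}\frac X{(\log X)^A}.
\]
\end{lem}

This is the second estimate of the cited theorem, with the parameters there taken to be $\vartheta=1/4$, $\kappa=1/10$ and $\nu=-1$. That theorem allows each prime an arbitrary coefficient in the closed unit disc, and we take the indicator function of $\bigcup\cQ_i$.

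We need a version in which the sets $\cQ_i$ do not move with $X$. Fix $U\ge2$, and from now on put
\[
v_i=4U(64U)^{i-1}(L/2)^{1/10},\qquad \cQ_i=\{p:v_i<\log p\le2v_i\}\qquad(1\le i\le I),
\]
where $I$ is maximal with $v_I\le L^{1/5}$. We call the $\cQ_i$ \emph{bands}. We have $I\asymp\log L$ and $\sum_{p\in\cQ_i}1/p=\log2+O(1/v_i)$.

\begin{lem}\label{replace}
For every $A>0$ there is $K=K(A,U)$ such that, uniformly for sets $T$ of $K$ bands and $y\le X\le y^U$,
\[
\sum_{h\ge1}\bigg|\ssum{a\in\cA_T\\ y<ah\le X}\big(f(ah)-g(ah)\big)\bigg|\ll XL^{-A}.
\]
\end{lem}

\begin{proof}
Use Lemma \ref{Hughes} with $c=8U$ and $w=L^{B_0+A+3}$, at each scale $X'=(X+1)/2^l\ge\sqrt y$ with $l\ge1$. At these scales $v_i/(4U)\le w_i\le v_i$, so our bands are admissible. Terms with $ah+1\le2\sqrt y$ and higher prime powers contribute at most $X^{1/2+o(1)}$, by the divisor bound. Thus
\begin{equation}\label{model}
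\sum_h\bigg|\ssum{a\in\cA_T\\ ah\le X}\big(f(ah)\log(ah+1)-\Lambda_w(ah+1)\big)\bigg|\ll XL^{-A}.
\end{equation}
The fundamental lemma and the Bombieri--Vinogradov theorem \cite[Lemma 6.3 and Theorem 17.1]{IK} give, uniformly for $m\ge1$ and $t\ge e^{v_1}$,
\[
\sum_{q\le t}\Lambda_w(mq+1)=\pi(t)\prod_{p\le w}\fs_p(m)+O(tL^{-A-1}).
\]
Here we used $\log t\gg L^{1/10}$ and $\log w\ll\log L$; for odd $m$ the formula is trivial. If $q$ lies in a band and $mq\le y^U$, then $q>w$ and $mq$ has $O(L)$ prime factors, so the product equals $\fs(mq)+O(L^{-A-1})$.

Write $a=a'q$ with $q$ in the first band of $T$, and apply this with $m=a'h$. For fixed $a'$ and $h$, replacing $\Lambda_w(ah+1)$ by $\fs(ah)$ changes the sum over $q$ by $O(XL^{-A-1}/(a'h))$. Summed over $a'$ and $h\le X$, this is $O(XL^{-A})$. So \eqref{model} holds with $\fs(ah)$ in place of $\Lambda_w(ah+1)$, for all $X\in[y,y^U]$. Partial summation against $1/\log(ah+1)$ completes the proof.
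\end{proof}

\section{Proof of Theorems \ref{main} and \ref{exact}: the Poisson law}

Suppose first that $\theta\to-\infty$. Then Theorem \ref{main} is contained in Theorem A. Theorem \ref{exact} follows from it, because
\[
2N(x,y)-N_1(x,y)\le\sum_{y<p\le x+1}\frac x{p-1}\sim\frac{x\log(x/y)}{\log x}.
\]
Otherwise we pass to subsequences, and work in one of three cases, with $U\ge2$ fixed.
\begin{itemize}
\item[(a)] $u\to u_0\in(1,U)$. Put $Y=Z=x$.
\item[(b)] $u\to1$ and $\theta$ is bounded below. Put $Y=x$ and $Z=x/y$.
\item[(c)] $u\to\infty$. Put $Y=Z=y^U$.
\end{itemize}
Implied constants may depend on $U$. In each case $Y\le y^U$ and $L^{0.7}\le\log Z\le UL$. We may also suppose that
\[
\rho_*:=\frac\xi{\log_2Z}\to\rho\in\Big[\frac1{\log2},2\Big].
\]
Put $s=s_0=\log\rho/\log2\le1$ and
\[
M=\frac{x\,(e/\rho_*)^\xi}{\sqrt{2\pi\xi}\,\log Z}.
\]
Since $e^\xi=(\log Z)^{\rho_*}$, we have
\begin{equation}\label{M}
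M=x(\log Z)^{\rho-1}L^{-s+o(1)}\ge x/L.
\end{equation}
Stirling's formula and the bound $\xi^k/k!\ll e^\xi/\sqrt\xi$ give
\begin{equation}\label{Pk}
xP_k\ll M\rho_*^{\,\xi-k}\quad(k\ge0),\qquad xP_k\sim M\rho^{\xi-k}\quad(k=\xi+O(1)).
\end{equation}
From $\sum_{n\le x}2^{\omega(n_Z)}\ll x\log Z$ we get
\begin{equation}\label{largek}
\#\{n\le x:\omega(n_Z)>10\log_2Z\}\ll xL^{-4}.
\end{equation}

For $n\le x$ let $\cD(n)=\{d\mid n:y<d\le Y\}$, and put
\[
\nu(n)=\sum_{d\in\cD(n)}f(d),\qquad \lambda(n)=\sum_{d\in\cD(n)}g(d),\qquad
\beta(n)=\tau(n_Z)\prod_{p\mid n,\ p\le L}\frac p{p-1}.
\]
If $d\in\cD(n)$, then $d\mid n_Z$ in cases (a) and (c), while $(n/d)\mid n_Z$ in case (b). So $d$ is always determined by $n$ and $d_Z$, and $|\cD(n)|\le\tau(n_Z)$. As $d$ has $O(L)$ prime factors, those above $L$ contribute $O(1)$ to $\fs(d)$. Hence, for some constant $C_0$,
\begin{equation}\label{lam}
\lambda(n)\le C_0\beta(n)/L\le C_02^{\omega(n_Z)-\xi}b(n).
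\end{equation}
Fix $B\ge1$. Since $1.44<\rho_*<3$, Lemma \ref{HR} (i), \eqref{Pk} and \eqref{largek} show that for large $y$,
\begin{equation}\label{tail}
\sum_{n\le x}\min\Big(1,\frac{\beta(n)^2}{B^2L^2}\Big)\ll M\sum_k\rho_*^{\,\xi-k}\min\Big(1,\frac{4^{k-\xi}}{B^2}\Big)+\frac x{L^4}\ll\frac M{\sqrt B}.
\end{equation}
The implied constant here does not depend on $B$. We shall compute moments over
\[
\cN=\{n\le x:\beta(n)\le BL\}.
\]

Fix $j,K\ge1$, and consider tuples $(n;d_1,\dots,d_j)$ with each $d_i\mid n$. A band is \emph{simple} for $n$ if it contains exactly one prime factor of $n$, counted with multiplicity. It is \emph{private} for the index $i$ if, in addition, that prime divides $d_i$ and divides no $d_l$ with $l\ne i$. The tuple is \emph{good} if every index has at least $K$ private bands, and \emph{bad} otherwise. These notions involve only the primes in the bands, all of which lie in $(L,Z]$. In a good tuple the $d_i$ are distinct.

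\begin{lem}\label{bad}
There is a fixed $\eta>0$ such that, uniformly for $t>0$, the number of bad tuples with $n\le t$, $\tau(n_Z)\le BL$ and $d_1,\dots,d_j\mid n_Z$ is $O((t/x)ML^{j-\eta})$.
\end{lem}

\begin{proof}
Let $n$ have $\iota(n)$ simple bands, and choose the $d_i\mid n_Z$ independently and uniformly. Each simple band is private for a given index with probability $2^{-j}$, independently of the other bands. Put $\mu=2^{-j-1}$. Applying Markov's inequality to $2^{-b}$, where $b$ is the number of bands private for that index, we see that the tuple is bad with probability at most $j2^K(1-\mu)^{\iota(n)}$. Also $\tau(n_Z)^j\le(BL)^{j-s}\tau(n_Z)^s$. The count is therefore
\begin{equation}\label{rankin}
\ll L^{j-s}\sum_{n\le t}\tau(n_Z)^s(1-\mu)^{\iota(n)}.
\end{equation}

Write $n=hm$, where $h$ is composed of primes in the bands and $m$ is free of them. Put $\chi(p)=0$ on the bands, $\chi(p)=\rho$ for the other $p\le Z$, and $\chi(p)=1$ for $p>Z$. The standard bound for sums of nonnegative multiplicative functions \cite[Theorem 01]{HT} gives
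\[
\sum_{m\le t/h}\tau(m_Z)^s\ll\frac th\exp\bigg(\sum_{p\le t/h}\frac{\chi(p)-1}p\bigg)\ll\frac th(\log Z)^{\rho-1}2^{-\rho I}.
\]
In the last step we extended the sum to all $p$. This can only increase it: the band $\cQ_i$ contributes $-\log2+o(1)$, and the gap $2v_i<\log p\le64Uv_i$ after it contributes $(\rho-1)\log(32U)+o(1)>1$.

The sum over $h$ factors over the bands:
\[
\sum_h\frac{\tau(h)^s(1-\mu)^{\iota(h)}}h=\big(2^\rho-\mu\rho\log2+o(1)\big)^I.
\]
Since $I\gg\log L$, \eqref{rankin} is $O(tL^{j-s-2\eta}(\log Z)^{\rho-1})$ for some $\eta>0$. Now use \eqref{M}.
\end{proof}

\begin{lem}\label{moments}
For fixed $B$ and $j\ge1$,
\[
\sum_{n\in\cN}(\nu(n))_j=\sum_{n\in\cN}\lambda(n)^j+o(M).
\]
\end{lem}

\begin{proof}
Take $K$ from Lemma \ref{replace} with $A=j+3$, and consider tuples with $n\in\cN$ and all $d_i\in\cD(n)$. The left side is the sum of $\prod f(d_i)$ over tuples with distinct $d_i$. The sum on the right is the sum of $\prod g(d_i)$ over all tuples.

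\emph{Bad tuples.} We have $g(d_i)\ll(\log L)/L$. So Lemma \ref{bad}, applied to the $(d_i)_Z$, shows that bad tuples contribute $o(M)$ on the right.

For the left side put $R=y^{1/(\log L)^2}$. By \cite[Theorem 07]{HT}, the number of $n\le x$ with $n_R>y$ is $O(xe^{-c(\log L)^2})$ for some $c>0$. Also $O(x/R)$ integers $n\le x$ are divisible by the square of a prime above $R$. Each $n\in\cN$ belongs to at most $(BL)^j$ tuples, so we may discard both kinds of $n$.

Now every $d_i$ has a prime factor above $R$. Choose one for each $i$, and let $q_1,\dots,q_l$ be the distinct primes chosen. Write
\[
n=n'q_1\cdots q_l,\qquad d_i=e_i\prod_{t\in J_i}q_t,\qquad J_i=\{t:q_t\mid d_i\}\ne\emptyset,\qquad e_i\mid n'.
\]
The pairs $(e_i,J_i)$ are distinct. There are $O(1)$ choices for $l$ and the $J_i$, and then $O(L^l)$ choices of powers of two $Q_t\ge R/2$ with $Q_t<q_t\le2Q_t$. Fix these, and put $Q=Q_1\cdots Q_l$.

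No $q_t$ lies in a band, so $(n';e_1,\dots,e_j)$ is bad. Moreover $n'\le x/Q$, $\tau(n'_Z)\le BL$, and $e_i$ is determined by $n'$ and $(e_i)_Z$ as before. Lemma \ref{bad} leaves $O(ML^{j-\eta}/Q)$ choices for $(n';e_1,\dots,e_j)$. For each, Lemma \ref{box} leaves at most $QL^{-j-l+o(1)}$ choices for the $q_t$. In total, bad tuples contribute at most $ML^{-\eta+o(1)}$ on the left.

\emph{Good tuples.} By telescoping, it suffices to show for each $i$ that
\begin{equation}\label{tel}
\sum_{\text{good tuples}}\big(f(d_i)-g(d_i)\big)\prod_{l<i}g(d_l)\prod_{l>i}f(d_l)=o(M).
\end{equation}
Adapting the selection in \cite[Lemma 14]{Hu}, let $T$ consist of the first $K$ bands which are private for $i$. Let $a\in\cA_T$ be the product of the prime factors of $n$ in these bands, and write $d_i=ah$ and $n=ahm$. Then $hm$ has no prime factor in these bands, and $d_l\mid hm$ for $l\ne i$.

Keep $T,h,m$ and the $d_l$ with $l\ne i$ fixed, and replace $a$ by another element of $\cA_T$. This changes neither $\beta(n)$ nor the private bands of any index. So if these data occur at all, they occur with exactly those $a\in\cA_T$ for which
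\[
y<ah\le\min(Y,x/m).
\]
Given $T,h,m$, fix one such $a$. The $d_l$ lie in $\cD(ahm)$, so there are at most $(BL)^{j-1}$ choices for them. Their weights lie in $[0,1]$, and there are at most $I^K\ll L$ sets $T$. By Lemma \ref{replace}, the sum in \eqref{tel} is
\[
\ll L^j\sum_{m\le x/y}\min(Y,x/m)L^{-j-3}\ll xL^{-2},
\]
which is $o(M)$ by \eqref{M}.
\end{proof}

\begin{lem}\label{Poisson}
For each fixed $r\ge0$,
\[
\#\{n\le x:\nu(n)=r\}=\sum_{n\le x}e^{-\lambda(n)}\frac{\lambda(n)^r}{r!}+o(M).
\]
\end{lem}

\begin{proof}
Fix $J\ge r+2$. For every integer $\nu\ge0$, the Bonferroni inequalities give
\[
\bigg|1_{\nu=r}-\sum_{j=r}^{J-1}\frac{(-1)^{j-r}(\nu)_j}{r!(j-r)!}\bigg|\le\frac{(\nu)_J}{r!(J-r)!}.
\]
By Taylor's theorem, the same holds for $\lambda\ge0$ with $e^{-\lambda}\lambda^r/r!$ in place of $1_{\nu=r}$ and $\lambda^j$ in place of $(\nu)_j$. Sum over $n\in\cN$ and apply Lemma \ref{moments}. By \eqref{lam} and \eqref{tail}, we have $\sum_{n\in\cN}\lambda(n)^J\ll(C_0B)^JM$, and $O(M/\sqrt B)$ integers $n\le x$ lie outside $\cN$. The error in the lemma is thus
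\[
\ll\frac{(C_0B)^J}{(J-r)!}M+\frac M{\sqrt B}+o(M),
\]
with an implied constant independent of $B$ and $J$. Let $y$, then $J$, then $B$ tend to infinity.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{exact}: the main term}

Put $\psi(t)=1-e^{-t}$ when counting $N(x,y)$, and $\psi(t)=t^re^{-t}/r!$ when counting $N_r(x,y)$. Call the count in question $N^\psi$. Note that $\psi(0)=0$, $|\psi'|\le1$ and $0\le\psi\le1$. Replacing the condition $p>y$ by $p-1>y$ affects $O(x/y)$ integers. So by Lemma \ref{Poisson},
\begin{equation}\label{red}
N^\psi=\Psi+o(M),\qquad \Psi:=\sum_{n\le x}\psi(\lambda(n)),
\end{equation}
except that in case (c) there is a further error of size at most $N(x,y^U)$.

Put $S_p(0)=\sigma_p(0)$ and $S_p(a)=\sigma_p(a)/2$ for $a\ge1$. Then
\begin{equation}\label{Sp}
S_p(0)=1+O(p^{-2}),\qquad S_p(1)=1+O(1/p),\qquad S_p(a)\le a+1.
\end{equation}
Hence $S=\prod_pS_p(a_p)$ converges almost surely, and the partial products are bounded in mean square. Write $H=H_1(\rho)$. Since $2^{s_m}=\rho$, we have
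\begin{equation}\label{ES}
H\,\E[S^{s_m}]=A(s_m).
\end{equation}
Let $D=D_{u_0}$ in case (a) and $D=D_1$ in case (b). In case (c), let $G_U=G1_{[0,U]}$ and $D=\E_\eps G_U(U\Sigma)$, formed with the Poisson process on $(0,1]$. In each case $D$ is independent of $S$, and $\kappa$ is as in Lemma \ref{SS}.

\begin{lem}\label{fixedk}
Uniformly for $|k-\xi|\le\xi^{2/3}$,
\[
\ssum{n\le x\\ \omega(n_Z)=k}\psi(\lambda(n))=xP_k\Big(\kappa H\,\E\,\psi(2^{k-\xi}SD)+o(2^{k-\xi})\Big).
\]
\end{lem}

\begin{proof}
Take any sequence of such $k$, and let $n$ be random as in Lemma \ref{joint}. By \eqref{lam} and Lemma \ref{HR} (i), $2^{\xi-k}\lambda(n)$ is bounded in mean square. It suffices to show that it tends in law to $SD$. Indeed, the variables can then be coupled so as to converge in mean, and the result follows from $|\psi'|\le1$ and Lemma \ref{SS}.

Given $n$, choose a random divisor $h$ of $n_Z$ as follows: independently for each $p^a\|n_Z$, give $p$ the exponent $i\in\{0,\dots,a\}$ with probability $\fs_p(p^i)/\sigma_p(a)$. The primes above $Z$ contribute $1+o(1)$ to $\fs(d)$ for $d\le Y$. Identifying $d_Z$ with $h$, we obtain
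\[
2^{\xi-k}\lambda(n)=(1+o(1))S(n)D(n),\qquad S(n)=\prod_{p\le Z}S_p(\operatorname{ord}_pn),
\]
where in cases (a), (b), (c) respectively $D(n)$ is
\[
\E_hG\Big(u\frac{\log h}{\log Z}\Big),\qquad
\PP_h\Big(\frac{\log(n_Z/h)}{\log Z}<\frac{\log(n/y)}{\log Z}\Big),\qquad
\E_hG_U\Big(U\frac{\log h}{\log Z}\Big).
\]
By Lemma \ref{HR} (ii), $\PP(p^a\mid n)\ll p^{-a}$. With \eqref{Sp}, this shows that the part of $S(n)$ coming from $p>w$ tends to $1$ in probability as $w\to\infty$, uniformly in $x$. The same lemma shows that in case (b), $\log(n/y)/\log Z\to1$ in probability.

Suppose for the moment that the function averaged in $D(n)$ is replaced by a fixed bounded Lipschitz function. Fix a small $\eta>0$. By Lemma \ref{HR} (iii), ignoring the primes up to $Z^\eta$ changes $D(n)$ by $O(\eta)$ on average. Ignoring the $t_i\le\eta$ has the same effect on $D$. With probability $1-o(1)$, each prime factor of $n$ in $(Z^\eta,Z]$ divides $n$ only once, and it then divides $h$ with probability $1/2+O(Z^{-\eta})$. So Lemma \ref{joint}, followed by $w\to\infty$ and $\eta\to0$, gives joint convergence of $(S(n),D(n))$ for such a function.

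The actual function is bounded and has at most two jumps, whose positions converge. Since $\Sigma$ has no atoms, we can enclose it between two fixed Lipschitz functions whose difference at $\Sigma$ has arbitrarily small mean. Therefore $(S(n),D(n))$ tends in law to $(S,D)$.
\end{proof}

\subsection*{Summation when $\rho<2$ or $r\ge2$}
We have $\psi(t)\le\min(1,t)$, and $\psi(t)\le\min(1,t^2)$ if $r\ge2$. By Lemma \ref{HR} (i) and \eqref{Pk}--\eqref{lam}, the $n$ with $|\omega(n_Z)-\xi|>C$ contribute $O(e^{-cC}M)+o(M)$ to $\Psi$, for some $c>0$. Lemma \ref{fixedk} and \eqref{Pk} then give
\begin{equation}\label{ksum}
\frac\Psi M=\kappa H\sum_{k\in\mathbb Z}\rho^{\xi-k}\,\E\,\psi(2^{k-\xi}SD)+o(1).
\end{equation}
The sum is positive, as $\PP(SD>0)>0$. For $v\ge0$, computing Fourier coefficients in $\xi$ yields
\[
\sum_{k\in\mathbb Z}\rho^{\xi-k}\psi(2^{k-\xi}v)=\frac1{\log2}\sum_{m\in\mathbb Z}\widetilde\psi(s_m)v^{s_m}e^{-2\pi im\xi},\qquad
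\widetilde\psi(\zeta)=\int_0^\infty\psi(t)\frac{dt}{t^{1+\zeta}}.
\]
Here $\widetilde\psi(\zeta)$ is $\Gamma(1-\zeta)/\zeta$ or $\Gamma(r-\zeta)/r!$, so the series converges absolutely. By \eqref{ES},
\begin{equation}\label{fourier}
\frac\Psi M=\frac\kappa{\log2}\sum_{m\in\mathbb Z}\widetilde\psi(s_m)A(s_m)\,\E[D^{s_m}]e^{-2\pi im\xi}+o(1).
\end{equation}

\subsection*{Part (i)}
In cases (a) and (c) we have $\rho=1/\log2$ and
\[
M\sim\sqrt{\frac{\log2}{2\pi}}\Big(\frac{\log Z}{\log y}\Big)^{\rho-1}M_1,\qquad M_1:=\frac x{(\log y)^\delta(\log_2y)^{1/2}}.
\]
Let $F^\psi$ denote \eqref{F} with the gamma factor $\widetilde\psi(s_m)$. In case (a), \eqref{red} and \eqref{fourier} give
\begin{equation}\label{seq}
N^\psi/M_1=F^\psi(\rho,u_0;\xi)+o(1).
\end{equation}

In case (c), the points $Ut_i$ form a Poisson process on $(0,U]$ of intensity $\rho\,dt/t$. If $J$ of them exceed $1$, then $2^JD$ is given by the formula for $D_\infty$, with $G_U$ in place of $G$ and with $\mathcal I$ running over subsets of these $J$ points. Now $D^{s_m}=\rho^{-J}(2^JD)^{s_m}$, and $U^{\rho-1}\rho^{-J}$ is the Radon--Nikodym derivative which changes the intensity on $(1,U]$ to $dt/t$. Hence
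\[
U^{\rho-1}\E[D^{s_m}]=\E[D_{\infty,U}^{s_m}],
\]
where $D_{\infty,U}$ is $D_\infty$ with $G_U$ in place of $G$. This variable increases to $D_\infty$ as $U\to\infty$.

The term with $1\le2^{k-\xi}v<2$ shows that $\sum_k\rho^{\xi-k}\psi(2^{k-\xi}v)\gg v^s$. Also $\Psi\le N(x,y)+o(M)$ by Lemma \ref{Poisson}. So \eqref{ksum} and Theorem A (i) bound $\E[D_{\infty,U}^s]$ independently of $U$. Thus $\E[D_\infty^s]<\infty$, and $\E[D_{\infty,U}^{s_m}]\to\E[D_\infty^{s_m}]$ by dominated convergence. The same lower bound shows that $F^\psi(\rho,\infty;\xi)>0$. Theorem A (i) also gives $N(x,y^U)\ll U^{-\delta}M_1$ with an absolute constant. Letting $U\to\infty$, we obtain \eqref{seq} with $u_0=\infty$.

We have now proved \eqref{seq} along every sequence with $y\to\infty$ and $u\to u_0\in(1,\infty]$. This forces continuity. Indeed, let $(u_i,\xi_i)\to(u_0,\xi_0)$. By \eqref{seq} we can choose $x_i$ and $y_i\ge i$, with $\xi\equiv\xi_i\pmod 1$ and $u=u_i$ (or $u\ge i$, if $u_i=\infty$), for which $N^\psi/M_1$ is within $1/i$ of $F^\psi(\rho,u_i;\xi_i)$. Applying \eqref{seq} to this new sequence gives $F^\psi(\rho,u_i;\xi_i)\to F^\psi(\rho,u_0;\xi_0)$. The uniformity in part (i) follows by compactness.

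\subsection*{Parts (ii) and (iii)}
In case (b) we have $\xi=\log_2x/\log2+o(1)$ and $\log_2Z=\alpha\log_2x$. Therefore $\rho_*=1/(\alpha\log2)+o(1/\xi)$ and
\begin{equation}\label{Mb}
M\sim\sqrt{\frac{\log2}{2\pi}}\,\frac x{(\log x)^{\delta_\alpha}(\log_2x)^{1/2}}.
\end{equation}
Increasing $\rho$ by $\eta$ adds to $(t_i)$ independent points whose sum has mean $\eta$. As $\Sigma$ has no atoms, it follows that $\E[D_1^{s_m}]$ is continuous in $\rho$. So if $\rho<2$ or $r\ge2$, part (ii) follows from \eqref{red}, \eqref{fourier} and \eqref{Mb}.

It remains to treat $N$ and $N_1$ when $\rho=2$. Here $\psi'(0)=1$. Put
\[
M'=x\sum_{k\le\xi}2^{k-\xi}P_k=\frac x{\log y\log Z}\sum_{k\le\xi}\frac{(2\log_2Z)^k}{k!}.
\]
By \eqref{Pk}, each term with $k=\xi+O(1)$ is asymptotic to $M$, so $M=o(M')$. For fixed $C$, the range $k>\xi-C$ contributes $O_C(M)$ to both $\Psi$ and $M'$.

Since $\theta$ is bounded below, $2\log_2Z\ge\xi-O(\sqrt\xi)$. So for $k\le\xi-\frac12\xi^{2/3}$, the $(k-1)$st term of $M'$ is at most $1-\frac13\xi^{-1/3}$ times the $k$th. The range $k<\xi-\xi^{2/3}$ therefore contributes $o(M')$ to $M'$. It contributes $o(M')$ to $\Psi$ as well, by \eqref{lam} and Lemma \ref{HR} (i).

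For the other $k$ we use Lemma \ref{fixedk}, together with
\[
\lim_{t\to0^+}\frac{\kappa H\,\E\,\psi(tSD)}t=e^\gamma A(1)\,\PP(\Sigma<1)=1.
\]
Letting $C\to\infty$, we conclude that $N(x,y)\sim N_1(x,y)\sim M'$.

If $\theta$ is bounded, then $(\xi-2\log_2Z)/\sqrt{2\log_2Z}=-2\theta\sqrt{\log2}+o(1)$. The central limit theorem for the Poisson distribution gives part (iii).

If $\theta\to\infty$, then $(2-\rho_*)\sqrt\xi\to\infty$. The term of $M'$ with $k=\lfloor\xi\rfloor-i$ is at most $(\rho_*/2)^i$ times the last term, with asymptotic equality for $i=o(\sqrt\xi)$. Hence $M'\sim M/(1-\rho_*/2)$. On the other hand, as $\rho'\to2^-$ the term $m=0$ dominates \eqref{F}, and $c_1A(s_0)\E[D_1^{s_0}]\to1$. So
\[
F^\psi(\rho',1;\xi)\sim\sqrt{\frac{\log2}{2\pi}}\,\frac1{1-\rho'/2}
\]
uniformly in $\xi$. Taking $\rho'=1/(\alpha\log2)$ and using \eqref{Mb}, we get part (ii). This completes the proof of Theorems \ref{main} and \ref{exact}. \qed

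\section{Proof of Theorem \ref{osc}}

Fix $\rho\in[1/\log2,2)$, and let $s=s_0$. Choose $p_0$ so large that for $p>p_0$ the term $a=0$ of $\sum_a\sigma_p(a)^sp^{-a}$ exceeds the sum of the other terms. For such $p$ the Euler factor of $A(s_m)$ is nonzero for every $m$. So the $m$th term of \eqref{F}, with $u=1$, vanishes only if
\begin{equation}\label{coef}
\E[D_1^{s_m}]\prod_{p\le p_0}\sum_{a\ge0}\frac{\sigma_p(a)^{s_m}}{p^a}
\end{equation}
does. Since $v^{s_m}=v^s\exp(2\pi im\log v/\log2)$, each factor in \eqref{coef} is the sequence of Fourier coefficients of a finite positive measure on $\mathbb R/\mathbb Z$. The measures belonging to the primes are discrete and nonzero. The measure belonging to $D_1$ has an atom, because $D_1=1$ whenever $\sum t_i<1$, an event of positive probability. The convolution of all these measures therefore has an atom, and is not a multiple of Lebesgue measure. So \eqref{coef} is nonzero for some $m\ne0$, and $F(\rho,1;\cdot)$ is nonconstant.

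Next let $\rho=1/\log2$. For fixed $u>1$ and $y\to\infty$ we have $\alpha\to1$ and
\[
(\log x)^{-\delta_\alpha}\sim(1-1/u)^{\rho-1}u^{-\delta}(\log y)^{-\delta}.
\]
Keep $\xi$ fixed modulo $1$, and let $u\to1^+$ so slowly that these relations and the formula in Theorem \ref{main} (i) remain valid. Part (ii) then applies too. Comparing the two formulas gives
\[
\lim_{u\to1^+}(u-1)^{1-\rho}F(\rho,u;\xi)=F(\rho,1;\xi),
\]
which proves the second assertion.

Finally, $|A(s_m)\E[D_u^{s_m}]|\le A(s)\E[D_u^s]$ in all cases. For $\sigma>0$, the ratio
\[
\Big|\frac{\Gamma(\sigma+it)}{\Gamma(\sigma)}\Big|^2=\prod_{n\ge0}\Big(1+\frac{t^2}{(\sigma+n)^2}\Big)^{-1}
\]
increases with $\sigma$, and it equals $1/\cosh\pi t$ at $\sigma=1/2$. Since $0<1-s<1/2$,
\[
\sum_{m\ne0}\Big|\frac{\Gamma(1-s_m)}{\Gamma(1-s)}\Big|\le2\sqrt2\sum_{m\ge1}e^{-\pi^2m/\log2}<2\cdot10^{-6}.
\]
As $|s/s_m|<1/9$ for $m\ne0$, the last assertion follows. The terms $m=0$ for $N_1$ and $N$ have ratio $s$, so the same bounds justify the remark about $N_1(x,y)/N(x,y)$ in the introduction. \qed

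\end{document}
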